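# Droplets are Compact and Scale like Domain Walls in Two-Dimensional Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** In simulations of the two-dimensional Gaussian Ising spin glass, the cheapest excitation that reverses the central spin appears to have a fractal volume and its own energy exponent. Hartmann and Moore argued from fits that both effects are corrections to scaling. We prove this without any scaling hypothesis. At every system size $L$, the mean droplet energy is within constant factors of the domain-wall energy, and the mean droplet volume is of order $L^2$. With high probability the droplet contains a solid square of side proportional to $L$.

The low-temperature behavior of spin glasses is disputed between replica symmetry breaking [1] and the droplet theory [2]. The latter makes two assumptions about the cheapest excitation of extent $L$ around a given spin. Its energy should scale as $L^\theta$, with the exponent of a domain wall, and it should be compact.

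Both assumptions have been questioned in two dimensions, where large samples can be solved exactly. Domain walls give $\theta\simeq-0.28$ [3], whereas Kawashima and Aoki found droplets with an energy exponent near $-0.45$ and a volume growing as $L^{1.80}$ [4]. Hartmann and Moore [5], using an algorithm that restricts the meandering of the droplet surface, saw the energy cross over towards the domain-wall law. They too measured a volume dimension of $1.80(1)$, but obtained a better fit with $L^2$ plus a correction. Later numerical results depended on how the droplets were generated [6,7], and Ref. [7] questioned the scaling of the energy distribution near zero. Rigorous work has produced macroscopic excitations whose energy is small compared with their surface [8], and has constrained the droplets associated with a single bond [9]. It does not determine the energy or the volume of the optimal droplet.

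In this letter we prove both assumptions for the droplets of Ref. [4], with unrestricted meandering.

The Hamiltonian is
$$\mathcal H=-\sum_{\langle i,j\rangle}J_{ij}S_iS_j,$$
with $S_i=\pm1$ on the square lattice and independent standard Gaussian couplings. Take the ground state $S^0$ on $\{-L,\dots,L\}^2$ with free boundaries. The *droplet* is the cheapest set of spins to reverse that contains the center and no boundary spin. Let $E_L$ be its energy and $V_L$ its volume. Let $\Delta_L$ be the mean absolute difference between the periodic and antiperiodic ground-state energies of an $L\times L$ cylinder with free ends.

**Theorem.** *There are constants $c,C,\eta>0$ such that, for all $L\ge l\ge3$ and $t,\delta>0$,*
$$c\Delta_L\le\mathbb EE_L\le C\Delta_L,\qquad 1-e^{-ct}\le\mathbb P(E_L\le t\Delta_L)\le Ct,\tag{1}$$
$$c\,(l/L)\le\mathbb EE_L/\mathbb EE_l\le C(l/L)^\eta,\tag{2}$$
$$\mathbb P\big(\text{the droplet contains every spin of }[-\delta L,\delta L]^2\big)\ge1-C\delta^\eta.\tag{3}$$
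*In particular, $cL^2\le\mathbb EV_L\le4L^2$.*

Thus the effective droplet and domain-wall exponents measured between sizes $l<L$ differ by at most $C/\ln(L/l)$. The effective volume dimension differs from $2$ by at most the same amount.

Below, $c$ and $C$ denote varying positive constants, and $\asymp$ means equality up to such factors. Lengths are rounded to integers. Geometric constructions are made at large scales, since bounded scales affect only the constants.

As in the matching approach [10], we work on the dual lattice. *Sites* are plaquettes, and edges cross bonds. The exterior of the square is one further site $o$, and the cylinder has two such sites, $o$ and $o'$. Write $\Lambda_r(x)$ for the square of sites of radius $r$ about $x$. Put
$$f_0(t)=\mathbb P(|J|>t),\qquad f_1=-f_0',\qquad f_2=f_0''.$$
On $t\ge0$, the function $f_0$ is log-concave and $f_2\ge0$.

Give the edge crossing $ij$ the weight $w_e=J_{ij}S^0_iS^0_j$. An excitation with boundary $\gamma$ costs $2w(\gamma)$, so $w$ lies in the convex cone $\mathcal K$ on which every cycle has nonnegative weight. By gauge symmetry all ground states are equally likely. With $n$ sites, Euler's formula therefore gives $w$ the density
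$$2^{1-n}\,\mathbf 1_{\mathcal K}(w)\prod_ef_1(|w_e|).\tag{4}$$
We have $E_L=2D$, where $D$ is the least weight of a cycle that surrounds the central spin and avoids $o$. The signed domain-wall energy is twice the least weight of a path from $o$ to $o'$.

For a family $\mathcal A$ of cycles, let $D_{\mathcal A}$ be its least weight and set $\rho(\mathcal A)=\lim_{t\downarrow0}\mathbb P(D_{\mathcal A}\le t)/t$. The function $\rho$ is monotone and subadditive.

**Lemma 1.** *The limit exists, and $\mathbb P(D_{\mathcal A}>t)\le e^{-t\rho(\mathcal A)}$. If $\mathcal A$ consists of all cycles separating two given spins, then also $\mathbb P(D_{\mathcal A}\le t)\le t\rho(\mathcal A)$.*

*Proof.* Marginals of log-concave functions are log-concave [11]. Hence $\mathbb P(D_{\mathcal A}>t)$ is log-concave in $t$, which gives the first two claims.

For the last claim, $w\in\mathcal K$ has minimizer $\gamma$ exactly when $w(\gamma)\ge0$ and
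$$w(\gamma'\setminus\gamma)\ge|w(\gamma'\cap\gamma)|$$
for every excitation boundary $\gamma'$ that preserves the relative sign of the two spins. The displayed constraints define a convex set that is invariant under negating $w$ on $\gamma$. On that set the density of $w(\gamma)$ is even and log-concave, hence nonincreasing for positive values. Summing over $\gamma$ shows that $D_{\mathcal A}$ has a nonincreasing density. ∎

We next represent $w$ by independent local variables. Give the two orientations $e,\bar e$ of each edge positive *costs*, independently for different edges, with
$$\mathbb P(X_e>a,\ X_{\bar e}>b)=f_0(a+b).$$
Apply the contraction algorithm of Chu, Liu and Edmonds [12], whose behavior for random costs was studied by Ray and Sen [13]. Initially every site is a *cluster*. Two moves are repeated until one cluster remains.

- For a current cluster $B$ not yet treated, subtract the least remaining outgoing cost $y_B$ from all its outgoing edges. Call $y_B$ its *width* and the minimizing edge its *pointer*.
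- When pointers form a cycle of current clusters, merge these *children* into a new cluster. Call the edges of the cycle its *links*.

An available move stays available, with the same outcome, after any other move. The resulting hierarchy is therefore independent of the order. Give the final cluster width zero, and define
$$a_e=\sum_{B:\ e\text{ leaves }B}y_B,\qquad\tilde X_e=X_e-a_e,\qquad W(v)=-\sum_{B\ni v}y_B.$$
Then $\tilde X_e\ge0$, with equality exactly for pointers. Conversely, any hierarchy with positive widths and positive $\tilde X$ on the non-pointers arises from a unique $X$. This change of variables is triangular with unit Jacobian. The widths of a specified hierarchy thus have density
$$\prod_{\{e,\bar e\}}f_{k(e)}(a_e+a_{\bar e}),\tag{5}$$
where $k(e)$ counts the pointers among $e,\bar e$. The same formula holds for a partial run, with $a_e$ the amount subtracted so far.

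The next construction is modeled on Sebő's description of distances in graphs without negative cycles [14]. Working from large clusters to small, we give each cluster not containing $o$ an *exit edge*. Its *base* $b(B)$ is the end of that edge in $B$. If $o\in B$, set $b(B)=o$. The child containing $b(B)$ inherits the exit edge of $B$, if there is one. Every other child chooses one of its two links by an independent fair coin. The two choices coincide for a *doubled pointer*, meaning a cycle $e,\bar e$.

Let $\epsilon(B,e)$ be $-1$ on the exit edge of $B$, $+1$ on its other boundary edges, and $0$ elsewhere. Define
$$w_e=\sum_B\epsilon(B,e)y_B+\xi_e.\tag{6}$$
Here $\xi_e=0$ on links, and elsewhere $\xi_e=\tilde X_e$ for a fixed orientation of the edge. A link has weight $\pm a_e\pm a_{\bar e}$, with one sign for each end.

**Lemma 2.** *The weights (6) have the density (4). The least weight of a path from $o$ to $v$ is $W(v)-W(o)$.*

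*Proof.* A cycle crosses the boundary of each cluster an even number of times, at most once with a minus sign. Hence $w\in\mathcal K$.

For $v\in B$ we build recursively a path $P(B,v)$ of links from $v$ to $b(B)$ such that
$$\sum_{e\in P(B,v)}\epsilon(B',e)=\mathbf 1_{b(B)\in B'}-\mathbf 1_{v\in B'}\tag{7}$$
for every cluster $B'\subseteq B$. If $v$ lies in the child containing $b(B)$, use that child's path. Otherwise go to the base of the child containing $v$, take its exit edge, and continue around the cycle to the child containing $b(B)$. Each intermediate child is entered or left at its base, so its own path crosses it. By induction, such a passage and its two links have signed count zero for every cluster in that child. This proves (7).

For the final cluster we obtain a path $P_v$ of weight $W(v)-W(o)$. By parity, no path from $v$ to $o$ has a smaller signed count for any cluster, so $P_v$ is optimal.

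Put $R_e=X_e+X_{\bar e}\ge|w_e|$. For a fixed hierarchy and fixed coins, the map $X\mapsto(w,R)$ is block triangular, and $X$ has density $\prod f_2(R_e)$. A cycle with $k$ distinct links has Jacobian $2$, because one child has signs $(+,+)$ on its two links and every other child has opposite signs. Its coins have probability $2^{1-k}$, and its two orientations give the same values of $(w,R)$. It therefore contributes a factor $2^{1-k}$ to the density. A doubled pointer has Jacobian $2$ and contributes the same factor with $k=2$. Non-links have unit Jacobian. Since $\sum(k-1)=n-1$, each unoriented hierarchy with its signs contributes $2^{1-n}\prod f_2(R_e)$ on its image.

We claim that these images are almost surely disjoint. First, $w$ has a density, so it determines the optimal paths $P_v$, and hence $W$ up to a constant. For $e=uv$, put $\lambda_e=R_e$ if $|w_e|=|W(u)-W(v)|$, and $\lambda_e=|w_e|$ otherwise. If $B$ is the smallest cluster containing $u$ and $v$, then
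$$W(u)+W(v)+\lambda_e\ge2h(B),\qquad h(B)=-\sum_{B'\supseteq B}y_{B'}.$$
Equality holds exactly for doubled pointers and for links with equal signs.

Recover the mergers in increasing order of $h$, by minimizing the left side over edges that join different current clusters. A doubled pointer identifies its merger at once. Otherwise the $k$ links carry only $k-1$ minus signs, so some minimizer $uv$ has signs $(+,+)$. The paths $P_u$ and $P_v$ go around the cycle in opposite directions and agree outside it. The other links are thus the edges of $P_u\triangle P_v$ joining different current clusters. The signs can then be read from $w$, which proves the claim.

Integrating over $R_e\ge|w_e|$ now shows that the density of $w$ is at most (4). Both have total mass one, so they agree. ∎

To explore the hierarchy locally, call a finite set $Q$ of sites *live* and all other sites *absorbing*. Run the algorithm inside $Q$ only, and let $X^Q$ be the remaining costs. The maximal clusters in $Q$ will be called *lakes*. Their pointers form no cycle. Following pointers from a site $z$ gives a chain of lakes ending at an absorbing site, the *stream* from $z$.

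A revealed stream may afterwards be treated as absorbing. About an edge from it to a live site, we have learned only a lower bound on the cost. We therefore allow edges at absorbing sites to have an *offset* $d\ge0$, meaning that their remaining costs have joint tail $f_0(d+a+b)/f_0(d)$.

We shall often use the following comparison.

**(M)** *Making a set $A$ absorbing, and increasing the offsets on its edges, cannot decrease the probability that a stream reaches $A$ within a given region.*

Indeed, the stream is unchanged until its first lake that meets $A$. It then stays inside that lake until it is absorbed, because a pointer never leaves the parent of its cluster. Offsets stochastically lower the costs into $A$, by log-concavity, and this can only stop the exploration earlier, in $A$.

An *ear* is an edge $e$ out of an absorbing site, followed by the stream from its head. The *rate* $\mu$ of a set of ears is the probability density that $X_e=0$ and the ear lies in that set, summed over $e$. It is computed from (5), with offsets included and $e$ counted as a pointer. Reversing the edges along an ear, while keeping its lakes and their widths, changes no factor in (5). Hence **$\mu$ is invariant under reversal of ears.**

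For an absorbing set $A$, let $O_t(A)$ consist of $A$ and the live sites reachable from it, through live sites, at $X^Q$-cost at most $t$. Pointers cost nothing, so $O_t$ grows by whole ears. The history gives only lower bounds on the unused outgoing costs. Conditionally, we are thus in the same setting with $O_t$ absorbing and new offsets, and ears occur at rate $\mu$. If $A$ is a cluster and all ears so far have returned to $O_t$, then the sets $O_t$ are the successive clusters containing $A$. The waiting times are their widths.

For disjoint absorbing sets $A,Z$, let $T(A,Z)$ be the first time an ear ends in $Z$.

**Lemma 3.** *The rate $\mu=\mu(A\to Z)$ does not decrease when live sites are added to $A$ or offsets at $A$ are increased. With $T=T(A,Z)$, we have $\mathbb P(T>t)\le e^{-\mu t}$. If there are no other absorbing sites, and $T'=T(Z,A)$, then*
$$\mathbb P(T\le t)\le\mu t,\qquad\frac1{2\mu}\le\mathbb ET=\mathbb ET'=\mathbb E|T-T'|\le\frac1\mu.$$

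*Proof.* Monotonicity follows by reversing the ears and applying (M). The rate from $O_t$ to $Z$ is therefore always at least $\mu$, which gives the exponential bound.

In the last case, put $G(s,t)=\mathbb P(T>s,T'>t)$. On this event $O_s(A)$ and $O_t(Z)$ are disjoint, since their streams end in $A$ and $Z$ respectively. Thus
$$-\partial_sG=\mathbb E\big[\mu(O_s(A)\to O_t(Z));\ T>s,\ T'>t\big]=-\partial_tG,$$
by reversal. So $G(s,t)=G(s+t,0)$. Rectangles have nonnegative probability, so $G(\cdot,0)$ is convex, and its initial slope is $-\mu$. This gives the linear bound and the bounds on the mean. Finally, $\min(T,T')$ has the law of $T/2$, which gives $\mathbb E|T-T'|=\mathbb ET$. ∎

Let $g(r)$ be the rate of ears from $\Lambda_r$ to the exterior of $\Lambda_{2r}$, with no offsets. Its reciprocal will be the energy scale at length $r$.

Suppose every path from $A$ to $Z$ meets one of $N$ squares $\Lambda_r(x_i)$, with each $\Lambda_{2r}(x_i)$ disjoint from $A$. Suppose also that there are no offsets outside these squares. By (M) and reversal, ears from $A$ meet any one square at rate at most $g(r)$. Hence
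$$\mu(A\to Z)\le Ng(r),\qquad\text{and in particular}\quad g(Kr)\le CKg(r).\tag{8}$$
For lower bounds we must steer streams and ears. The next two lemmas play the role of the Russo–Seymour–Welsh estimates of percolation. In both, every connected component of the absorbing set has diameter at least $r$.

**Lemma 4.** *Let $\Gamma$ be a curve of length at most $Mr$ from a point $x$ to an absorbing site $q$. Suppose each $z\in\Gamma$ is at distance at least $\min(|z-q|,r/10)$ from the absorbing set. With probability at least $c(M)$ one can reveal a union of streams that lies within $r/100$ of $\Gamma$, comes within $r/100$ of $x$, and is absorbed only within $r/100$ of $q$.*

We call such a union a *road*.

*Proof.* If two lattice paths have end-to-end vectors $a,b$, then at least $|a\times b|$ lattice translates of the second meet the first. Indeed, on the torus $\mathbb R^2/(\mathbb Za+\mathbb Zb)$ they become loops of intersection number $\pm1$. Every class of translations therefore produces an intersection.

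Put $s=r/10^6$. Let $P\subset\Lambda_s(p)$ be a path from $p$ to a site $p+a$ on the boundary of that square. A *free stream of radius $s$* is a stream from the center of a live square to its boundary at distance $s$, without offsets. By symmetry under quarter turns, its displacement $b$ satisfies $|a\times b|\ge s^2/2$ with probability at least $1/2$.

Fewer than $s^2/4$ sites of $\Lambda_{2s}(p)$ are within $s/100$ of the line through $p$ and $p+a$. Averaging over translations gives a site outside this strip whose free stream meets $P$ with probability at least $c$. On that event, add this stream, stopped at $P$, to $P$. We obtain a connected set $P'\subset\Lambda_{3s}(p)$ whose extent in every direction is at least $cs$.

For some $b_*=(-100s,\beta)$, a free stream of radius $100s$ from the origin ends in $\Lambda_s(b_*)$ with probability at least $c$. It then contains a path in $\Lambda_{2s}(b_*)$ whose ends are at least $s$ apart. At least $cs^2$ translates of this path meet $P'$, all by vectors in $\Lambda_{5s}(p-b_*)$. Average again and use (M). We find a site $z\in\Lambda_{5s}(p-b_*)$ whose stream reaches $P$ inside $\Lambda_{210s}(p)$ with probability at least $c$. The same holds for every lattice-symmetric image of $b_*$.

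By (M), further absorbing sites and offsets only make absorption within this square more likely. Once its stream is revealed, $z$ belongs to a large connected absorbing set, so the step can be repeated from $z$. Two steps with opposite $\beta$ move by $200s$ along a chosen axis, with error at most $10s$ in each coordinate. Then $O(M)$ such moves follow $\Gamma$ from $q$ to $x$. The distance hypothesis prevents contact with the original absorbing set except near $q$. ∎

Roads can serve as barriers. A connected set crossing $\Lambda_{2r}\setminus\Lambda_r$ crosses, the short way, one of the four rotations of $[r,2r]\times[-2r,2r]$. Suppose a road's curve begins along the long midline of that rectangle, overshoots both ends by at least $r$, and afterwards stays away from the midline. The connected set must then meet the road.

**Lemma 5.** *Let $\Gamma$ have length at most $Mr$ and join absorbing sites $p,q$ with $|p-q|\ge200r$. Suppose each $z\in\Gamma$ is at distance at least $\min(|z-p|,|z-q|,100r)$ from the absorbing set. Consider ears that start within $r$ of $p$, end within $r$ of $q$, stay within $100r$ of $\Gamma$, and have no lake of diameter above $100r$. Their rate is at least $c(M)g(r)$.*

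*Proof.* Let $u$ be the last point of $\Gamma$ at distance $40r$ from $p$. The open disc of radius $40r$ about $u$ is live.

Temporarily make $\Lambda_r(u)$ absorbing. Ears from it cross one of the four rectangles at rate at least $g(r)/4$. Build a road along that rectangle's midline, around the boundary of $\Lambda_{4r}(u)$, and straight to $p$. Given the road, (M) shows that ears reach it at rate at least $g(r)/4$, and they then follow it to near $p$. Reverse these ears. We conclude that ears starting near $p$ reach $\Lambda_r(u)$, staying within $41r$ of $u$, at rate at least $cg(r)$.

At least a quarter of this rate again crosses one particular rectangle. Make $\Lambda_r(u)$ live again. Build a road along that rectangle's midline, around the boundary of $\Lambda_{4r}(u)$, and along $\Gamma$ from its last point on that boundary to $q$. This road stays far from $p$. By (M), the ears just described reach it at rate at least $cg(r)$ and follow it to near $q$. Each of their lakes lies within $41r$ of $u$ or within one short stream of the road. ∎

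Lemma 5 has three immediate consequences. First, a straight curve across an annulus, together with (8), gives
$$g(r')\asymp g(r)\quad\text{when }r'\asymp r.\tag{9}$$
Second, on the cylinder $W(o')-W(o)=T(o,o')-T(o',o)$, and $\mu(o\to o')\asymp g(L)$ by (8) and Lemma 5. Lemmas 2 and 3 therefore give
$$\Delta_L\asymp1/g(L).\tag{10}$$
Third, let $Q$ be a rectangle of width $s$ and bounded aspect ratio. By Lemmas 3 and 5, it has a lengthwise crossing in either direction whose $X^Q$-cost $T$ satisfies
$$\mathbb ET^2\le C/g(s)^2.\tag{11}$$
Four such crossings, directed counterclockwise, contain a directed circuit in $\Lambda_{2s}\setminus\Lambda_s$ that obeys the same bound.

We also need circuits that lie in a single cluster. Call a cluster a *shield* of a square if it avoids the square and contains a circuit around it.

**Lemma 6.** *There is $M$ such that $\Lambda_{Mr}\setminus\Lambda_r$ contains a shield of $\Lambda_r$ with probability at least $31/32$.*

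*Proof.* Separated annuli are independent, so it suffices to obtain probability $c$ for some $M$. Let primed squares be centered at $z_0=(1000r,0)$.

We first produce a large cluster. Reveal the stream $\pi$ from $z_0$ in $\Lambda'_r$, including its final site $z$, which we may assume is on the right. Treating $\pi$ as absorbing, build a horizontal road of length $r$ that arrives from the left at the leftmost site $q$ of $\pi$.

Condition on this, and continue the stream from $z_0$ in $\Lambda'_{8r}$, now with $\pi$ live and the road absorbing. It either ends in the road or crosses one of the four rectangles of $\Lambda'_{8r}\setminus\Lambda'_{4r}$. One of these five events has probability at least $1/5$. If it is a crossing, add a second road along that rectangle's midline, around the boundary of $\Lambda'_{3r}$, and to the leftmost site of the first road. By (M), in every case the stream ends in a road with probability at least $c$. Pointers then lead from $z$ to a site of $\pi$ near $q$ and back to $z$. So $\Lambda'_{10r}$ contains a cluster of diameter at least $r/2$.

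Let $N$ count the minimal such clusters. They are disjoint, and $\mathbb EN\ge c$. Formula (5) and $f_0(a+b)\le f_0(a)f_0(b)$ give $\mathbb E[N(N-1)]\le(\mathbb EN)^2$.

Condition only on the internal structure of one such cluster $A$, and grow $O_t(A)$. Let $T$ be the first time an ear leaves $\Lambda'_{50r}$. By (8) and Lemma 3, $\mathbb ET\ge c/g(r)$. For $t<T$, take two sites of $O_t$ at maximal distance and extend the segment between them outwards at both ends. Join the extensions by a simple curve that goes once around $\Lambda_r$, well away from it, and whose $r/50$-neighborhood has no holes. By Lemma 5 at scale $r/10^4$, ears follow this curve at rate at least $cg(r)$. The ear at time $T$ therefore does so with probability at least $cg(r)\mathbb ET\ge c$, and it completes a shield.

The number $N'\le N$ of successful clusters thus has $\mathbb EN'\ge c\,\mathbb EN$. Hence $\mathbb P(N'>0)\ge(\mathbb EN')^2/\mathbb EN^2\ge c$. ∎

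We can now show that the energy scale falls by a power between any two lengths. This uniformity is what will force the droplet to be compact.

**Lemma 7.** *There is $\alpha>0$ such that $g(Ks)\ge cK^\alpha g(s)$ for all $K,s\ge1$.*

*Proof.* By (9) we may take $K$ and $s$ to be large integers. On the cylinder of size $8Ks$, put $F=W(o')-W(o)$, which has mean zero. By (10), it suffices to show that $\sqrt{\operatorname{Var}F}\le CK^{-\alpha}/g(s)$.

We first write $F$ in terms of local variables. Define $\hat X_e=a_e+\tilde X_{\bar e}$. This reverses every pointer cycle and preserves the clusters, the widths and all sums $X_e+X_{\bar e}$. Its Jacobian is one. Hence $\hat X$ has the same law as $X$ and gives the same $F$. This reversal, and its use with a flow, are zero-temperature analogues of Sabot's method for Dirichlet environments [15].

Call a cluster small if it has diameter at most $20s$ and contains neither $o$ nor $o'$. Let $\tau_e$ be the cost left after subtracting only the widths of small clusters. Let $U(v)$ be minus the total width of the other clusters containing $v$. A hat denotes the same quantity computed from $\hat X$. For an edge $e$ from $u$ to $v$,
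$$\hat\tau_e=\tau_{\bar e}+U(v)-U(u).\tag{12}$$

Take a coarse grid of spacing $8s$, whose $K$ columns run from $o$ to $o'$. For consecutive points $x,y$ of a column, let $d(x,y)$ be the least $\tau$-cost from $x$ to $y$ within distance $10s$ of the segment $xy$. Let $m(y)$ be the least $\tau$-cost of reaching $y$ from outside $\Lambda_{3s}(y)$, with $m(o)=m(o')=0$. Clearly $d(x,y)\ge m(y)$.

For an upper bound, use (11) to place directed circuits of scale $s$ around $x$ and $y$, and a crossing from inside the first to inside the second. At $o$ or $o'$ no circuit is needed. Their $\tau$-costs are at most their $X^Q$-costs. The stream from $x$ in $\Lambda_{3s}(x)$ reaches the first circuit at no cost, and the path attaining $m(y)$ meets the second. Therefore
$$\omega(x,y)=[d(x,y)-m(y)]-[d(y,x)-m(x)]$$
has second moment at most $C/g(s)^2$. It depends only on edges within $40s$ of the segment.

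By (12), $\omega+\hat\omega$ is the increment of $2U-m-\hat m$ from $x$ to $y$. Let $H=K^{-1}\sum\omega$, summed over all steps of all columns. The increments telescope to $H+\hat H=2F$. Consequently
$$\operatorname{Var}F=\operatorname{Cov}(F,H).\tag{13}$$
Split $H=H_1+H_2$, where $H_2$ contains the steps within $\sqrt K\,s$ of the ends. Each step is correlated with boundedly many others, so
$$\operatorname{Var}H_1\le C/g(s)^2,\qquad\operatorname{Var}H_2\le CK^{-1/2}/g(s)^2.$$

It remains to show that $F$ is only weakly correlated with local variables. We use the orthogonal decomposition $F=\sum_{I\ne\emptyset}F_I$ over sets of undirected edges [16], with annuli as in the study of noise sensitivity [17].

A shield makes $F$ independent of the costs in the shielded square. To see this, contract the shield. By Edmonds' theorem [12], the least cost of a spanning tree directed towards $v$ is $\sum_{B\not\ni v}y_B$, which is $W(v)$ plus a constant. The contracted shield is a cut vertex, so its interior contributes equally for $v=o$ and $v=o'$.

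Consider the sum of the $F_I$ with $I\subset\Lambda_{Mr+1}(x)$ that have an edge in $\Lambda_r(x)$. It vanishes on the event of Lemma 6, and that event is independent of the edges in $\Lambda_r(x)$. Take its conditional expectation given those edges, and apply the Cauchy–Schwarz inequality:
$$\sum_{I\subset\Lambda_r(x)}\mathbb EF_I^2\le\frac1{32}\sum_{\substack{I\subset\Lambda_{Mr+1}(x)\\ I\text{ meets }\Lambda_r(x)}}\mathbb EF_I^2.\tag{14}$$

Put $r_j=100s(3M)^j$. Let $\nu_j$ be the sum of $\mathbb EF_I^2$ over sets of diameter at most $r_j$ at distance at least $\sqrt K\,s-2r_j$ from the ends. Sum (14), with $r=r_j$, over all $x$ whose square contains such a set. A set of diameter at most $r_j$ lies in at least $r_j^2$ squares and meets at most $16r_j^2$. Every set on the right is counted in $\nu_{j+1}$ and meets at most $36M^2r_j^2$ squares. Thus
$$\nu_j\le\tfrac1{32}\big[16\nu_j+36M^2(\nu_{j+1}-\nu_j)\big],$$
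and so $\nu_j\le(1-c)\nu_{j+1}$. Iterating while $4r_{j+1}\le\sqrt K\,s$ gives $\nu_0\le CK^{-2\alpha}\operatorname{Var}F$ for some $0<\alpha\le1/4$.

All nonconstant components of $H_1$ belong to sets counted in $\nu_0$. By (13),
$$\operatorname{Var}F\le\frac C{g(s)}\Big(\sqrt{\nu_0}+K^{-1/4}\sqrt{\operatorname{Var}F}\Big)\le\frac{CK^{-\alpha}}{g(s)}\sqrt{\operatorname{Var}F}.\qquad∎$$

We return to the square sample. The first task is to construct cheap droplets.

**Lemma 8.** $\mathbb P(D>t)\le e^{-cg(L)t}$.

*Proof.* Grow $O_t$ from $o$, and let $T$ be the time at which it first meets $\Lambda_{0.99L}$. By (8) and Lemma 3, $\mathbb ET\ge c/g(L)$.

For $t<T$, take the segment joining $(\pm0.9L,-0.5L)$ and extend each end straight to the nearest site of $O_t$. By Lemma 5 with $r=L/10^5$, ears follow this curve at rate at least $cg(L)$. Hence the ear at time $T$ does so with probability at least $c$. It then lies below the central spin, and its lakes have diameter at most $L/1000$.

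Given this event, take the polygon through
$$(-0.5L,-0.4L),\quad(-0.5L,0.5L),\quad(0.5L,0.5L),\quad(0.5L,-0.4L),$$
and extend each end to the nearest site of $O_T$. Ears follow this curve at rate at least $cg(L)$. Such a second ear passes above the central spin and joins two distinct lakes $B_1,B_2$ of the first ear. With probability $1/4$, the coins make the exit edges of $B_1$ and $B_2$ face each other along the first ear.

Suppose that all this happens, and that the second ear is the next one to occur, after waiting time $y_{O_T}$. Join it to the part of the first ear between $B_1$ and $B_2$, crossing each lake by its path $P(B,\cdot)$. The resulting cycle surrounds the central spin and avoids $o$. It enters or leaves every lake by that lake's exit edge, so (7) shows that no cluster inside a lake contributes to its weight. It crosses the boundary of $O_T$ twice. Its weight is therefore exactly $2y_{O_T}$.

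Letting the waiting time tend to zero shows that the droplet boundaries have $\rho\ge cg(L)$. Lemma 1 completes the proof. ∎

For the opposite bound, let $\Phi(v)$ be the total width of the clusters that contain $o$ but not $v$. These clusters are nested and have no exit edge. By (6), a cycle through $u$ and $v$ therefore satisfies
$$w(\gamma)\ge2\,[\Phi(v)-\Phi(u)].\tag{15}$$
Suppose that $r\le R$ and that $\Lambda_{4R}(x)$ lies inside the sample. The minimum of $\Phi$ on $\Lambda_r(x)$ is $T(o,\Lambda_r(x))$. By (8) and Lemma 3,
$$\mathbb P\Big(\min_{\Lambda_r(x)}\Phi\le t\Big)\le tg(r).\tag{16}$$

Along an edge $e$, the function $\Phi$ increases by at most $X^Q_e$ whenever $o\notin Q$. Use (11) to place circuits around $x$ at the scales $R,4R,16R,\dots$ that fit in the sample. Join them by inward crossings, the first of which starts at $o$. We obtain a circuit in $\Lambda_{2R}(x)\setminus\Lambda_R(x)$ on which $\Phi\le Y$, where Lemma 7 gives
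$$\mathbb EY\le C\sum_{j\ge0}\frac1{g(4^jR)}\le\frac C{g(R)}.\tag{17}$$

**Lemma 9.** *For $1\le l\le L$, let $D(l)$ be the least weight of a cycle separating the spins $(0,0)$ and $(l,0)$. Then $\mathbb P(D(l)\le t)\le Ctg(l)$.*

*Proof.* Take $R=Kr$, with $K$ a large constant. By (16), (17) and Lemma 7, with probability at least $1/2$ we have
$$\min_{\Lambda_r(x)}\Phi\ge\frac1{4g(r)},\qquad Y\le\frac1{8g(r)}.$$
By (15), every cycle that meets $\Lambda_r(x)$ and leaves $\Lambda_{2Kr}(x)$ then has weight at least $1/(4g(r))$. The exponential bound of Lemma 1 shows that these cycles have $\rho\le Cg(r)$.

A separating cycle crosses the segment between the two spins. Cover this segment by squares of radius $r=d/(8K)$, where $d$ is the distance from the square's center to the nearer endpoint. Boundedly many squares suffice for each dyadic range of $d$. A separating cycle that meets $\Lambda_r(x)$ must leave $\Lambda_{2Kr}(x)$, which contains neither spin.

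Boundedly many bonds near the endpoints remain. The least weight of a cycle crossing a given bond is $|J_{ij}+\zeta|$, with $\zeta$ independent of $J_{ij}$, so each contributes at most $f_1(0)$ to $\rho$. By Lemma 7, the total is at most
$$C\sum_{2^j\le l}g(2^j)\le Cg(l).$$
The last part of Lemma 1 gives the claim. ∎

The energy statements now follow. Since $D\ge D(L)$, Lemmas 8 and 9 together with (10) prove (1). Equation (8) and Lemma 7 then give (2).

We turn to the volume. We may assume that $\delta$ is small and $\delta L\ge1$. Put $r=\delta L+1$ and $R=\sqrt{rL}$. If the droplet misses a spin of $[-\delta L,\delta L]^2$, its boundary meets $\Lambda_r$. There are two cases.

If the boundary stays in $\Lambda_{2R}$, then $D(3R)\le D$. By Lemmas 8 and 9, for any $t>0$ this has probability at most
$$Ctg(R)+\frac C{tg(L)}.$$
Otherwise the boundary meets the circuit of (17), and (15) gives $\min_{\Lambda_r}\Phi\le Y+D/2$. For any $t'>0$ this has probability at most
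$$t'g(r)+\frac C{t'g(R)}.$$
Optimizing over $t$ and $t'$ and using Lemma 7, we bound the total probability by
$$C\sqrt{\frac{g(R)}{g(L)}}+C\sqrt{\frac{g(r)}{g(R)}}\le C\delta^{\alpha/4}.$$
This proves (3). Fixing a small $\delta$ gives $\mathbb EV_L\ge cL^2$ and completes the proof of the theorem.

In summary, optimal droplets in the two-dimensional Gaussian spin glass have volume dimension exactly $2$, and their energy follows the domain-wall energy at every scale. The measured dimension $1.80$ and the apparent difference between the two energy exponents cannot persist at large sizes. If either energy exponent exists as a limit, so does the other, and they are equal. We have not proved that this limit exists, nor determined the correction exponent fitted in Ref. [5]. The argument relies on planar duality, so the proposed extension of that picture to three dimensions remains open.

**References**

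[1] G. Parisi, Phys. Rev. Lett. **43**, 1754 (1979).

[2] W. L. McMillan, J. Phys. C **17**, 3179 (1984); D. S. Fisher and D. A. Huse, Phys. Rev. Lett. **56**, 1601 (1986); A. J. Bray and M. A. Moore, in *Heidelberg Colloquium on Glassy Dynamics* (Springer, 1987).

[3] A. K. Hartmann and A. P. Young, Phys. Rev. B **64**, 180404 (2001); H. Khoshbakht and M. Weigel, Phys. Rev. B **97**, 064410 (2018).

[4] N. Kawashima, arXiv:cond-mat/9910366; N. Kawashima and T. Aoki, arXiv:cond-mat/9911120.

[5] A. K. Hartmann and M. A. Moore, Phys. Rev. Lett. **90**, 127201 (2003).

[6] L. Berthier and A. P. Young, arXiv:cond-mat/0304576.

[7] A. K. Hartmann and M. A. Moore, Phys. Rev. B **69**, 104409 (2004).

[8] S. Chatterjee, arXiv:2301.04112.

[9] C. M. Newman and D. L. Stein, arXiv:2510.27507.

[10] I. Bieche, R. Maynard, R. Rammal and J. P. Uhry, J. Phys. A **13**, 2553 (1980).

[11] A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).

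[12] Y. J. Chu and T. H. Liu, Sci. Sinica **14**, 1396 (1965); J. Edmonds, J. Res. Natl. Bur. Stand. **71B**, 233 (1967).

[13] G. Ray and A. Sen, arXiv:2401.13238.

[14] A. Sebő, J. Combin. Theory B **49**, 10 (1990).

[15] C. Sabot, Probab. Theory Relat. Fields **151**, 297 (2011).

[16] B. Efron and C. Stein, Ann. Statist. **9**, 586 (1981).

[17] C. Garban, G. Pete and O. Schramm, Acta Math. **205**, 19 (2010).
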